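\documentclass{amsart}
\usepackage{amssymb}
\title[Green functions of surface groups]{A tameness theorem for the Green functions of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\GGG}{\mathcal{G}}
\newcommand{\III}{\mathcal{I}}
\newcommand{\KKK}{\mathcal{K}}
\newcommand{\OOO}{\mathcal{O}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\QQQ}{\mathcal{Q}}
\newcommand{\RRR}{\mathcal{R}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\WWW}{\mathcal{W}}
\newcommand{\YYY}{\mathcal{Y}}
\newcommand{\Bfrak}{\mathfrak{B}}
\newcommand{\Sfrak}{\mathfrak{S}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
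\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Corollary}[subsection]{Corollary}

\begin{document}
\begin{abstract}
We prove that the Green function of a periodic finite-range operator on a hyperbolic surface group is a globally subanalytic function of the energy, the coefficients and the magnetic flux. It follows that the Lott--L\"uck conjecture, on positivity and rationality of Novikov--Shubin invariants, holds for surface groups and for their central extensions by $\ZZ^d$. It also follows that the number of spectral gaps is bounded uniformly in the flux, so that the Ten Martini problem has a negative answer on hyperbolic lattices. As in Anderson's local law for anticommutators, the proof combines linearization, stability of a Schwinger--Dyson equation and a connectedness argument. The new ingredient is a generalized resolvent obeying a bound that does not depend on the operator.
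\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and formulation of the main result}

The Green function of a periodic finite-range operator on a free group is algebraic \cite{Aomoto}, \cite{Sauer}, \cite{ABS}, and this controls the spectral measure at every energy. The reason is that a tree can be cut at a single edge. A surface group has no such finite cuts, and its Green functions are not expected to be algebraic; see \cite[\S1]{Gouezel}. We show that they are globally subanalytic, which for spectral theory serves equally well. This settles the Lott--L\"uck conjecture for surface groups and the lattice form of the hyperbolic Ten Martini problem. The plan of the proof comes from Anderson's paper \cite{Anderson} on random matrices.

\subsection{Setup for the main result}
General notation is collected in \S\ref{section:Notation}.

\subsubsection{Groups and fluxes}
A {\em surface group} is the fundamental group of a closed orientable surface of genus at least two. Fix a group $\Gamma$ containing a surface group with finite index, for example a cocompact Fuchsian group. Fix $d\geq0$ and a bounded map $\omega:\Gamma\times\Gamma\to\RR^d$ such that
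$$\omega(1,x)=\omega(x,1)=0,\qquad \omega(x,y)+\omega(xy,w)=\omega(x,yw)+\omega(y,w).$$
To a {\em flux} $\theta\in[0,1]^d$ we attach the cocycle $\sigma=\exp(2\pi\ii\,\theta\cdot\omega)$.

\subsubsection{Periodic operators}
Define unitary operators on $\ell^2(\Gamma)$ by
$$U_g\delta_x=\sigma(g,x)\delta_{gx},\qquad V_g\delta_x=\sigma(x,g)\delta_{xg}.$$
Every $U_g$ commutes with every $V_h$. Fix $n\geq1$ and a finite set $\Omega\subset\Gamma$ containing $1$. For $(\theta,a)\in[0,1]^d\times\Mat_n^\Omega$ let
\begin{equation}\label{eq:A}
A=\sum_{g\in\Omega}a_g\otimes V_g\qquad\mbox{on }\ell^2(\Gamma;\CC^n).
\end{equation}
For $\theta=0$ this is a general matrix over the group ring, acting by convolution.

For a surface group one can take $\omega$ to be a bounded integer cocycle generating $H^2(\Gamma;\ZZ)$ \cite{NR}. Every circle-valued cocycle is then cohomologous to some $\sigma$. Thus, up to gauge, \eqref{eq:A} includes the Harper operator of any regular hyperbolic tiling in any constant magnetic field.

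\subsubsection{Spectral measures}
For self-adjoint $A$ put $\mu_A(I)=\tr\one_I(A)(1,1)$. The support of $\mu_A$ is the spectrum of $A$, and its atoms are the eigenvalues. Its Stieltjes transform is
$$M_A(z)=\tr\,(A-z)^{-1}(1,1)\qquad(\Im z>0).$$

\subsubsection{Subanalyticity}
The word {\em subanalytic} always means globally subanalytic, that is, definable in the structure $\RR_{\mathrm{an}}$. The definition, and the facts (S1)--(S5) that we use, are stated in \S\ref{section:Subanalytic}.

\begin{Theorem}\label{Theorem:Main}
The set $\III$ of pairs $(\theta,a)$ for which $A$ is invertible on $\ell^2(\Gamma;\CC^n)$ is subanalytic. For all $x,y\in\Gamma$ the function $(\theta,a)\mapsto A^{-1}(x,y)$ is subanalytic on $\III$.
\end{Theorem}
\noindent That these functions are real-analytic on $\III$ is obvious. The theorem is about their behavior at the boundary of $\III$, including the points where they blow up.

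The first consequence concerns band structure.

\begin{Corollary}\label{Corollary:Bands}
Let $A$ be self-adjoint.

(i) For every $t\in\RR$ there are $q\geq1$ and $\epsilon>0$ such that $M_A$ is a convergent Laurent series in $(z-t)^{1/q}$, with finite principal part, on $\{\Im z>0,\ |z-t|<\epsilon\}$. The measure $\mu_A$ consists of finitely many atoms and a density which is real-analytic off a finite set. For small $s>0$, both $\mu_A((t,t+s])$ and $\mu_A([t-s,t))$ are convergent power series in $s^{1/q}$.

(ii) The number of spectral gaps and the number of eigenvalues of $A$ are bounded by a constant independent of $\theta$ and $a$.
\end{Corollary}
\noindent On $\ZZ^2$ the Harper operator has Cantor spectrum at every irrational flux \cite{AJ}. In the hyperbolic plane, Carey--Hannabuss--Mathai--McCann \cite{CHMM} and Marcolli--Mathai \cite{MM} showed by $K$-theory that rational flux allows only finitely many gaps in a bounded interval. Their Ten Martini problem asks whether irrational flux can produce infinitely many. By (ii), no lattice Hamiltonian of finite range does so. The loss of fractal structure had been observed numerically in \cite{SUTB}.

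The closest earlier results to (i) that we know are the following. Gou\"ezel and Lalley \cite{GL}, \cite{Gouezel} found the leading singularity for symmetric random walks at one energy, the spectral radius. Bordenave \cite{Bordenave} proved $\mu_A(I)=O(1/\log(1/|I|))$ for short intervals $I$, for a class of operators that includes the standard adjacency operator of a surface group. Nachmias \cite{Nachmias} excluded eigenvalues for adjacency operators of regular hyperbolic tilings.

\begin{proof}
The function $\eta\mapsto M_A(t+\ii\eta)$ is subanalytic. By (S3) it is a convergent Laurent series in some $\eta^{1/q}$ for small $\eta>0$, and the identity theorem extends the expansion to a half-disc. So $M_A$ continues analytically across $(t-\epsilon,t)$ and $(t,t+\epsilon)$. By Stieltjes inversion, on each of these intervals $\mu_A$ has a density given by a Laurent series in $s^{1/q}$, where $s$ is the distance to $t$. The density is integrable, so all exponents exceed $-1$ and we may integrate termwise. Covering the spectrum by finitely many intervals $(t-\epsilon,t+\epsilon)$ finishes (i).

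The spectrum of $A$, and the finite set of $t$ such that $\lim_{\eta\downarrow0}\eta\,\Im M_A(t+\ii\eta)>0$, are the fibers over $(\theta,a)$ of two subanalytic sets. Now (S2) gives (ii).
\end{proof}

For the second consequence let $T$ be a finite matrix over the complex group ring of a group $\Lambda$, acting by convolution, and put $F_T(\lambda)=\mu_{T^*T}((0,\lambda^2])$. The {\em Novikov--Shubin invariant} of $T$ is
$$\alpha(T)=\liminf_{\lambda\downarrow0}\frac{\log F_T(\lambda)}{\log\lambda},$$
or the symbol $\infty^+$ if $F_T$ vanishes near $0$. The Novikov--Shubin invariants of a finite complex are those of the boundary matrices of its universal cover. Lott and L\"uck conjectured that they are positive, and rational when finite \cite{LL}, \cite[Conjecture 2.82]{Luck}.

\begin{Corollary}\label{Corollary:LL}
Suppose that $\Lambda$ has a subgroup of finite index which is a central extension of a surface group by $\ZZ^d$, where $d\geq0$. For every matrix $T$ over $\CC\Lambda$, either $F_T$ vanishes near $0$ or
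$$F_T(\lambda)\sim c\,\lambda^{\alpha}\,|\log\lambda|^j\qquad(\lambda\downarrow0),$$
where $c>0$, $\alpha$ is a positive rational number and $j\geq0$ is an integer. If $d=0$ then $j=0$. In particular, the Lott--L\"uck conjecture holds for all finite complexes with fundamental group $\Lambda$.
\end{Corollary}
\noindent The conjecture was known for virtually abelian groups \cite{Lott} and virtually free groups \cite{Sauer}. It is false for general groups \cite{Grabowski}. As far as we know, even positivity was open for surface groups. The case $d=1$ covers the fundamental groups of closed Seifert manifolds with hyperbolic base.

\begin{proof}
Restriction to a subgroup of finite index multiplies $F_T$ by the index, so assume that $\Lambda$ is itself the central extension. By \cite{NR} it is defined by a bounded $\ZZ^d$-valued cocycle $\omega$. Fourier transformation in $\ZZ^d$ decomposes $T^*T$ into operators $A_\theta$ of the form \eqref{eq:A}, whose coefficients are trigonometric polynomials in $\theta$. Thus
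$$F_T(\lambda)=\int_{[0,1]^d}\mu_{A_\theta}((0,\lambda^2])\,d\theta .$$
By Corollary \ref{Corollary:Bands}, $\mu_{A_\theta}$ consists of a density and a bounded number of atoms. Both are obtained as limits from $M_{A_\theta}$. Hence the density is subanalytic in $(\theta,t)$, and the total mass of the atoms in $(0,\lambda^2]$ is subanalytic in $(\theta,\lambda)$.

By (S5) and (S3), near $0$ the function $F_T$ is a polynomial in $\log\lambda$ whose coefficients are convergent Laurent series in some $\lambda^{1/q}$. If it is not zero, its leading term has the stated form with $\alpha$ rational. Since $F_T(\lambda)\to0$, we have $\alpha>0$. For $d=0$ use Corollary \ref{Corollary:Bands}(i) instead.
\end{proof}

\subsection{Further comments on the method}
\subsubsection{}
From \cite{Anderson} we take the following scheme. One embeds the resolvent, by linearization, in a generalized resolvent governed by a quadratic Schwinger--Dyson equation. One bounds the relevant solution and shows that it is nondegenerate, hence stable. Finally one identifies the resolvent by showing that a certain set is open and closed. In \cite{Anderson} the unknown is a $3$-by-$3$ matrix and the bound comes from an explicit formula. Our equation has infinitely many unknowns, and most of the work goes into the bound.

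\subsubsection{}
The Green function itself can be arbitrarily large. What enters the Schwinger--Dyson equation, however, is only the total current through a curve, and this is unchanged if one subtracts the curl of a stream function. Theorem \ref{Theorem:Current} provides a local stream function after whose subtraction the current is uniformly bounded. Near a bounded solution the equation is Fredholm, and the classical Lyapunov--Schmidt reduction makes it finite-dimensional.

\subsubsection{}
Two steps have precedents in \cite{Gouezel}. The bound \eqref{eq:KBound} is a substitute for \cite[Lemma 2.5]{Gouezel}, whose proof needs positive coefficients. Our angular cutoffs play the role of the barriers used there. In Proposition \ref{Proposition:Translate} we move a subspace off itself by means of a spectral gap, as Lubotzky and Zelmanov do for dimension expanders \cite{LZ}.

\subsubsection{}
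Planarity and finite range are both used in an essential way. We prove nothing about differential operators, for which the Ten Martini problem was also posed, nor about hyperbolic groups of higher dimension.

\subsection{Outline of the paper}
Notation is fixed in \S\ref{section:Notation}, and \S\ref{section:Subanalytic} recalls facts about subanalytic sets. In \S\ref{section:SD} we linearize and derive the Schwinger--Dyson equation, and in \S\ref{section:Stability} we prove its stability. The bound on currents occupies \S\ref{section:Current}. We use it in \S\ref{section:Generalized} to construct the generalized resolvent. Theorem \ref{Theorem:Main} is proved in \S\ref{section:Proof}.

\section{Notation}\label{section:Notation}
\subsection{Operators}
We write $\Mat_{k\times\ell}$ and $\Mat_k$ for spaces of complex matrices. An operator $X$ on $\ell^2(\Gamma;\CC^k)$ has blocks $X(x,y)\in\Mat_k$. Functions on $\Gamma$ act by multiplication, and $U_g$ acts on each coordinate. We have
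\begin{equation}\label{eq:Phases}
U_gU_h=\sigma(g,h)U_{gh},\quad V_hV_g=\sigma(g,h)V_{gh},\quad U_y^*U_x=\sigma(x,x^{-1}y)U_{x^{-1}y}^*.
\end{equation}
If $X$ commutes with all $U_g$, then
\begin{equation}\label{eq:Periodic}
X(y,x)=\sigma(x,x^{-1}y)X(x^{-1}y,1).
\end{equation}

\subsection{The tiling}
Suppose that $\Gamma$ is a surface group of genus $\mathsf g$. Tile the hyperbolic plane of curvature $-1$ by regular $4\mathsf g$-gons, with $4\mathsf g$ of them at each vertex. Then $\Gamma$ acts by orientation-preserving isometries, simply transitively on the vertices and on the faces. We identify $\Gamma$ with the set of vertices. There is a set $S$ of $2\mathsf g$ generators such that each edge is uniquely of the form $xe_s=(x,xs)$ with $x\in\Gamma$ and $s\in S$.

We write $x\sim x'$ for adjacency, $\dist$ for hyperbolic distance, and
$$|x|=\dist(1,x),\quad \Ball_\rho=\{x\in\Gamma:|x|\leq\rho\},\quad \Gamma_r=\{x\in\Gamma:r\leq|x|<r+1\}.$$
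A {\em half-plane} is an open or closed region bounded by a geodesic. For a half-plane $D$ put $\norm{\psi}_D=\norm{\one_D\psi}$.

\subsection{Elementary geometry}
We use the following standard facts.

(G1) If the angle at $c$ between $a$ and $b$ is at least $\pi/3$, then $\dist(a,b)\geq\dist(a,c)+\dist(c,b)-C$. An edge with endpoint $x$ subtends at $c$ an angle of at most $Ce^{-\dist(c,x)}$. A disc of radius $r$ contains at most $Ce^r$ vertices.

(G2) Given $y\in\Gamma$ and $r,t\geq0$, at most $C(t)$ vertices $x$ satisfy $\bigl||x|-r\bigr|\leq t$ and $|y|\geq|x|+\dist(x,y)-t$. Indeed, such vertices lie near the segment $[1,y]$.

(G3) For any half-planes $D$ and $D'$ there is $g\in[\Gamma,\Gamma]$ with $gD\subset D'$. Indeed, the normal subgroup $[\Gamma,\Gamma]$ has the whole circle as its limit set. It therefore contains an element whose attracting point is inside the arc at infinity of $D'$ and whose repelling point is outside that of $D$. Take a high power.

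\subsection{Uniform constants}
In \S\ref{section:SD} we introduce an operator $B$ with $m$-by-$m$ blocks. A constant is {\em uniform} if it depends only on $\Gamma$, $m$ and fixed geometric choices. It may not depend on $\theta$, on $B$, or on $\norm{B^{-1}}$. The letter $C$ denotes uniform constants, whose values may vary.

\section{A quick overview of subanalytic sets}\label{section:Subanalytic}
Start with the semialgebraic sets and the graphs of real-analytic functions restricted to compact cubes inside their domains. The {\em subanalytic} sets are those obtained from these by finitely many Boolean operations, products and coordinate projections. A function is subanalytic if its graph is. We identify $\CC$ with $\RR^2$. For (S1)--(S3) see \cite{vdD} and \cite{DM}.

(S1) A set defined from subanalytic sets by a first-order formula is subanalytic. This applies to images, closures of fibers, compositions and limits.

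(S2) A subanalytic set has finitely many connected components, and they are subanalytic. The fibers of a subanalytic set under a coordinate projection have a bounded number of components.

(S3) A subanalytic function of one real variable $\eta$ is given for small $\eta>0$ by a convergent series $\sum_{k\geq k_0}c_k\eta^{k/q}$, with $k_0\in\ZZ$ and $q$ a positive integer.

(S4) Let $\Delta$ be a closed polydisc. The ring $\OOO(\Delta)$ of functions holomorphic near $\Delta$ is Noetherian \cite{Frisch}. By Hilbert's basis theorem, the common zero set in $\Delta\times\CC^k$ of any family of elements of $\OOO(\Delta)[X_1,\dots,X_k]$ is defined by finitely many of them. It is therefore subanalytic.

(S5) Let $f(\lambda,v)\geq0$ be subanalytic and integrable in $v\in\RR^k$ for each $\lambda$. Then $\int f(\lambda,v)\,dv$ is a polynomial in subanalytic functions of $\lambda$ and logarithms of positive subanalytic functions of $\lambda$ \cite{CLR}.

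\section{Linearization and the Schwinger--Dyson equation}\label{section:SD}

\subsection{Passage to a surface group}\label{subsection:Index}
Let $\Gamma'$ be a surface group of index $k$ in $\Gamma$, with right coset representatives $x_1,\dots,x_k$. The orthonormal basis $\{U_h\delta_{x_j}:h\in\Gamma',\ j\leq k\}$ identifies $\ell^2(\Gamma;\CC^n)$ with $\ell^2(\Gamma';\CC^{nk})$, compatibly with the operators $U_h$ for $h\in\Gamma'$. In this basis $A$ has the form \eqref{eq:A} over $\Gamma'$. Matrix entries change only by values of $\sigma$, which are subanalytic in $\theta$. From now on, therefore, $\Gamma$ is a surface group.

\subsection{The linearization trick}\label{subsection:Linearization}
An operator $X_0+X_1X_2$ is invertible if and only if
$$\begin{bmatrix}X_0&X_1\\ X_2&-1\end{bmatrix}$$
is invertible, and then its inverse is the upper left corner of the inverse of this matrix. (For group rings the device goes back to Higman \cite{Higman}.) By \eqref{eq:Phases}, each term of \eqref{eq:A} of word length at least two is a product of two shorter terms. After finitely many applications we reach a {\em nearest-neighbor} operator
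\begin{equation}\label{eq:B}
B=\sum_{g\in\{1\}\cup S\cup S^{-1}}b_g\otimes V_g\qquad\mbox{on }\HHH=\ell^2(\Gamma;\CC^m).
\end{equation}
Here $m$ depends only on $n$ and $\Omega$, and $b$ is a subanalytic function of $(\theta,a)$. The operator $B$ is invertible exactly when $A$ is, and $A^{-1}$ is a corner of $B^{-1}$.

In what follows $B$ is any invertible operator of the form \eqref{eq:B}, not necessarily self-adjoint. Put $G=B^{-1}$, and let $G_1$ be the column $x\mapsto G(x,1)$. Since $\omega$ is bounded, $B$ and $G$ are norm-continuous functions of $(\theta,b)$.

\subsection{The commutator identity}
For a bounded antisymmetric function $\kappa$ on oriented edges, let $B_\kappa$ be the operator with blocks $B(x,x')\kappa(x,x')$ for $x\sim x'$ and zero blocks elsewhere. For a bounded function $f$ on $\Gamma$ put $df(x,x')=f(x')-f(x)$. Then $B_{df}=Bf-fB$. Hence for $\psi\in\HHH$,
\begin{equation}\label{eq:Commutator}
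fB\psi=0\quad\Longrightarrow\quad GB_{df}\psi=f\psi .
\end{equation}

\subsection{Cutoff functions}
Fix a Lipschitz function $\chi:[0,\pi]\to[0,1]$ equal to $0$ on $[0,\pi/3]$ and to $1$ on $[2\pi/3,\pi]$. For a vertex $y\neq1$ let $c$ be the midpoint of $[1,y]$. Let $f_y(x)$ be the value of $\chi$ at the angle at $c$ between $1$ and $x$. (If $x=c$, take the angle to be $\pi/2$.) Let $c_y$ be a vertex nearest to $c$.

We have $f_y(1)=0$ and $f_y(y)=1$. By (G1), $f_y$ is constant on each of the balls of radius $|y|/2-C$ about $1$ and $y$, and
\begin{equation}\label{eq:Gradient}
|df_y(x,x')|\leq Ce^{-\dist(c_y,x)} .
\end{equation}
In particular $df_y$ is square summable. If $df_y(x,x')\neq0$, then the edge meets the double sector of angles $[\pi/3,2\pi/3]$. So (G1) also gives
\begin{equation}\label{eq:Support}
df_y(x,x')\neq0\quad\Longrightarrow\quad \min(|x|,|x^{-1}y|)\geq\frac{|y|}{2}+\dist(c_y,x)-C .
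\end{equation}

\subsection{The Schwinger--Dyson equation}
For $Y,Y':\Gamma\to\Mat_m$ and $y\neq1$ put
$$Q(Y',Y)(y)=\sum_{x}\sum_{x'\sim x}df_y(x,x')\,\sigma(x,x^{-1}y)\,Y'(x^{-1}y)B(x,x')Y(x'),$$
and put $Q(Y',Y)(1)=0$. By the {\em Schwinger--Dyson equation} we mean the system
\begin{equation}\label{eq:SD}
BY=\delta_1I_m,\qquad Y(y)=Q(Y,Y)(y)\quad\mbox{for all }y\neq1,
\end{equation}
where $BY$ is computed pointwise. The column $G_1$ is a solution. To see this, apply \eqref{eq:Commutator} to it with $f=f_y$, evaluate at $y$, and use \eqref{eq:Periodic}.

For functions on $\Gamma$ with values in a fixed space of matrices, carrying the Hilbert--Schmidt norm, let $\Bfrak_\alpha$ be the Banach space defined by
$$\norm{Y}_\alpha=\sup_{r=0,1,2,\dots}e^{-\alpha r}\Bigl(\sum_{x\in\Gamma_r}\norm{Y(x)}^2\Bigr)^{1/2}.$$
Square summable functions lie in $\Bfrak_0$. For $\beta<\alpha$ the inclusion $\Bfrak_\beta\subset\Bfrak_\alpha$ is compact. Write $\Bfrak=\Bfrak_{1/4}$. The next estimate shows that $Q$ averages growth rates.

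\begin{Proposition}\label{Proposition:Bilinear}
For $k,k':\Gamma\to[0,\infty)$ put $q(1)=0$ and
$$q(y)=\sum_x\sum_{x'\sim x}|df_y(x,x')|\,k'(x^{-1}y)\,(k(x)+k(x'))\qquad(y\neq1).$$
If $\alpha,\alpha'\in[0,1/4]$, then $\norm{q}_{(\alpha+\alpha')/2}\leq C\norm{k}_\alpha\norm{k'}_{\alpha'}$.
\end{Proposition}
\begin{proof}
The functions $k_1(x)=\sum_{x'\sim x}(k(x)+k(x'))$ and $k_2(x)=k'(x^{-1})$ satisfy $\norm{k_1}_\alpha\leq C\norm{k}_\alpha$ and $\norm{k_2}_{\alpha'}=\norm{k'}_{\alpha'}$. For $c\in\Gamma$ put
$$h_i(c)=\sum_{x:\ |x|\geq|c|+\dist(c,x)-C}e^{-\dist(c,x)}k_i(x)^2 .$$
By \eqref{eq:Gradient}, \eqref{eq:Support} and the Cauchy--Schwarz inequality,
$$q(y)^2\leq C\,h_1(c_y)\,h_2(y^{-1}c_y).$$
The map $y\mapsto(c_y,y^{-1}c_y)$ is injective, and for $y\in\Gamma_r$ both components have length within $C$ of $r/2$. By (G2), each $x$ occurs in $h_1(c)$ for boundedly many $c$ of such length, and then $\dist(c,x)\geq|x|-r/2-C$. Summing over these $c$ gives
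$$\sum_ch_1(c)\leq C\norm{k}_\alpha^2\sum_{j\geq r/2-C}e^{-(j-r/2)}e^{2\alpha j}\leq Ce^{\alpha r}\norm{k}_\alpha^2 .$$
The same holds for $h_2$ with $k'$ and $\alpha'$. Multiply the two bounds.
\end{proof}

\section{Stability of the Schwinger--Dyson equation}\label{section:Stability}
Equation \eqref{eq:SD} may have solutions in $\Bfrak$ other than $G_1$. They cannot come close to it.

\begin{Proposition}\label{Proposition:Stability}
Let $(\theta_\nu,b_\nu)\to(\theta,b)$, where the corresponding operators $B_\nu$ and $B$ are invertible. Let $Y_\nu\in\Bfrak$ solve \eqref{eq:SD} for $B_\nu$, and suppose that $Y_\nu\to G_1$ in $\Bfrak$. Then $Y_\nu=B_\nu^{-1}(\cdot,1)$ for all large $\nu$.
\end{Proposition}
\begin{proof}
Consider the linear map
$$LX=X(1)\delta_1+Q(X,G_1)+Q(G_1,X).$$
Since $G_1\in\Bfrak_0$, Proposition \ref{Proposition:Bilinear} shows that $L$ maps $\Bfrak_\beta$ boundedly into $\Bfrak_{\beta/2}$ for $0<\beta\leq1/4$. In particular $L$ is compact on $\Bfrak$.

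We first prove nondegeneracy: if $X\in\Bfrak$, $X=LX$ and $BX=0$, then $X=0$. By iteration, $X\in\Bfrak_\beta$ for all $\beta>0$. So $e^{-\beta|\cdot|}X$ is square summable for all $\beta>0$. It is annihilated by $e^{-\beta|\cdot|}Be^{\beta|\cdot|}$. As in the argument of Combes and Thomas \cite{CT}, this operator tends to $B$ in norm as $\beta\downarrow0$, so it is invertible for small $\beta$. Hence $X=0$.

Now suppose that along a subsequence $Y_\nu$ differs from $Y_\nu'=B_\nu^{-1}(\cdot,1)$. Let $X_\nu$ be their difference, normalized in $\Bfrak$. Let $Q_\nu$ be the bilinear map attached to $B_\nu$. Subtracting the two instances of \eqref{eq:SD} gives $B_\nu X_\nu=0$ and
$$X_\nu=X_\nu(1)\delta_1+Q_\nu(X_\nu,Y_\nu)+Q_\nu(Y_\nu',X_\nu).$$
Both $Y_\nu$ and $Y_\nu'$ tend to $G_1$, and $Q_\nu\to Q$ in norm because $\omega$ is bounded. Thus $X_\nu-LX_\nu\to0$. By compactness of $L$, a subsequence of $X_\nu$ converges to a unit vector $X$ with $X=LX$ and $BX=0$. This contradicts nondegeneracy.
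\end{proof}

\section{A uniform bound for currents}\label{section:Current}

\subsection{Setup for the technical result}
We say that $\psi\in\HHH$ {\em solves on} a half-plane $D$ if $B\psi$ vanishes at every vertex in $D$. Let
$$\GGG_\rho=\{\psi\in\HHH: B\psi\mbox{ is supported in }\Ball_\rho\}.$$
This space has dimension $m\,\#\Ball_\rho$, and $U_g\GGG_\rho\subset\GGG_{\rho+|g|}$.

Fix a point $p$ in the interior of a face such that no segment $[p,gp]$ contains a vertex. Almost every point will do. For an oriented edge $e$, define $\ell(e),r(e)\in\Gamma$ so that $\ell(e)p$ and $r(e)p$ lie in the faces to the left and to the right of $e$. Let $B_e=B_\kappa$, where $\kappa$ is $1$ on $e$, $-1$ on its reverse and $0$ elsewhere. Given a bounded operator $\Psi$ on $\HHH$, put
\begin{equation}\label{eq:J}
\Psi_g=U_g\Psi U_g^*,\qquad J_e=GB_e-\Psi_{\ell(e)}+\Psi_{r(e)} .
\end{equation}
Note that $J_{xe}=U_xJ_eU_x^*$. We think of $GB_e$ as the current along $e$, and of $\Psi_g$ as a stream function on the faces.

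\begin{Theorem}\label{Theorem:Current}
There are uniform constants $\rho$, $R$ and $C$ such that, for every invertible $B$, one can choose $\Psi$ with the following properties.

(i) The operators $\Psi$ and $J_{e_s}$, $s\in S$, take values in $\GGG_\rho$ and depend only on the restriction of their argument to $\Ball_\rho$.

(ii) If $H$ is a half-plane with $\dist(1,H)\geq R$ and $\psi$ solves on its complement $H^c$, then $\norm{J_{e_s}\psi}\leq C\norm{\psi}_{H^c}$ for all $s\in S$.
\end{Theorem}
\noindent The proof is completed in \S\ref{subsection:ProofCurrent}, after four propositions.

\subsection{Cuts}
Let $\gamma$ be an oriented piecewise geodesic curve with finitely many pieces which avoids the vertices, starts in $\Gamma p$, and ends either in $\Gamma p$ or at infinity. Let $\kappa(e)$ be the signed number of times that $\gamma$ crosses $e$ from left to right, and write $B_\gamma=B_\kappa$. This operator is additive under concatenation, and $U_gB_\gamma U_g^*=B_{g\gamma}$. The union of two adjacent faces is convex, so $B_e=B_{[\ell(e)p,\,r(e)p]}$.

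The segment $[p,gp]$ meets at most $C(1+|g|)$ edges. Hence
\begin{equation}\label{eq:Phi}
\Phi_g:=GB_{[p,gp]}\quad\mbox{satisfies}\quad\rank\Phi_g\leq C(1+|g|),\quad \Phi_g\HHH\subset\GGG_{|g|+C},
\end{equation}
and $\Phi_g\psi$ depends only on the restriction of $\psi$ to $\Ball_{|g|+C}$.

A {\em cut} is a curve as above which has at most two pieces and ends at infinity.

\begin{Proposition}\label{Proposition:Cuts}
Let $\gamma$ and $\gamma'$ be cuts with the same initial point, both lying in a half-plane $D$. If $\psi$ solves on $D$, then $\norm{GB_\gamma\psi-GB_{\gamma'}\psi}\leq3\norm{\psi}_D$.
\end{Proposition}
\begin{proof}
Work in the Klein model. Form a closed curve from $\gamma$, a part of the arc at infinity of $D$, and the reverse of $\gamma'$. Let $f(x)$ be its winding number about the vertex $x$. Then $|f|\leq3$, $f$ vanishes off $D$, and $B_\gamma-B_{\gamma'}=\pm B_{df}$. Apply \eqref{eq:Commutator}.
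\end{proof}

\begin{Proposition}\label{Proposition:Translate}
Fix a subsemigroup $\Sfrak\subset\Gamma$ containing two elements that do not commute. For every subspace $\VVV\subset\HHH$ of dimension at most $N$ there are $g\in\Sfrak$ with $|g|\leq C\log(N+2)$, and $\Pi:\HHH\to\VVV$ with $\norm{\Pi}\leq2$, such that $\Pi$ is the identity on $\VVV$ and zero on $U_g\VVV$.
\end{Proposition}
\begin{proof}
Let $P$ be the orthogonal projection onto $\VVV$ and put $h(x)=(\tr P(x,x))^{1/2}$, so that $\norm{h}^2\leq N$. Let $\lambda$ be the untwisted left regular representation. For $P'=U_gPU_g^*$, the Cauchy--Schwarz inequality for the Hilbert--Schmidt norm gives
$$\norm{PP'}^2\leq\tr(PP')\leq\sum_xh(x)h(g^{-1}x)=\langle h,\lambda(g)h\rangle .$$
Noncommuting elements $v,w\in\Sfrak$ generate a nonamenable group. By Kesten's criterion \cite{Kesten}, the operator
$$\tfrac13\bigl(\lambda(v)+\lambda(v^2)+\lambda(vw)\bigr)=\tfrac13\lambda(v)\bigl(1+\lambda(v)+\lambda(w)\bigr)$$
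has norm $\vartheta<1$. Expanding its $j$th power, we find $g\in\Sfrak$ with $|g|\leq Cj$ and $\langle h,\lambda(g)h\rangle\leq N\vartheta^j$. Choose $j\leq C\log(N+2)$ so that $N\vartheta^j\leq1/4$. Then $\Pi=(1-PP'P)^{-1}P(1-P')$ has the required properties.
\end{proof}

The third proposition is a quantitative form of the remark that a product of commutators has determinant one, and so cannot be a strict contraction in finite dimension.

\begin{Proposition}\label{Proposition:Algebra}
Let $\FF$ be a group generated by a finite set $E$, let $w_0\in E\cap[\FF,\FF]$, and let $k\geq1$. There are a finite set $E'\subset\FF$ and a constant $C'$, depending only on these data, with the following property. Let $\xi_1,\dots,\xi_k$ be vectors in a complex representation of $\FF$. Let $t_w\in\Mat_k$, $w\in E$, satisfy $\norm{t_w}\leq1$ and $\norm{t_{w_0}}\leq1/2$. Then each $\xi_l$ is a linear combination, with coefficients of modulus at most $C'$, of the vectors
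$$w'\Bigl(w^{-1}\xi_i-\sum_jt_w(i,j)\xi_j\Bigr)\qquad(w'\in E',\ w\in E,\ 1\leq i\leq k).$$
\end{Proposition}
\begin{proof}
Treat the entries of the $t_w$ as indeterminates. Put
$$\tau=\prod_{j=1}^k\det\bigl(1-{\textstyle\bigwedge^j}t_{w_0}\bigr),$$
and let $\RRR$ be the polynomial ring over $\CC$ in these indeterminates, with $\tau$ inverted. Consider the left $\RRR[\FF]$-module with generators $\epsilon_1,\dots,\epsilon_k$ and relations
$$w^{-1}\epsilon_i=\sum_jt_w(i,j)\epsilon_j\qquad(w\in E,\ 1\leq i\leq k).$$
We claim that this module is zero.

Let $\VVV$ be the $\RRR$-span of the generators. For $w\in E$, the element $w^{-1}$ maps $\VVV$ injectively into itself. Suppose that $\VVV\neq0$, and let $\pfrak$ be a minimal prime of its support. As $\RRR$ is Noetherian, $\VVV_\pfrak$ is nonzero and has finite length. So the injections $w^{-1}$ are bijections of $\VVV_\pfrak$.

It follows that $\FF$ acts on $\VVV_\pfrak/\pfrak\VVV_\pfrak$. By Nakayama's lemma this vector space over the residue field has a dimension $j$ with $1\leq j\leq k$. The element $w_0^{-1}$ acts on it with determinant $1$, and this action is a quotient of the endomorphism defined by $t_{w_0}$. Hence $1$ is an eigenvalue of $\bigwedge^jt_{w_0}$ modulo $\pfrak$. Then $\pfrak$ contains the unit $\tau$, which is impossible. This proves the claim.

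Thus in the free module each $\epsilon_l$ is a fixed $\RRR[\FF]$-linear combination of the relators. Substitute the given matrices and vectors into these identities. Since $\norm{t_{w_0}}\leq1/2$, we have $|\tau|\geq2^{-2^k}$. So the finitely many coefficients are bounded.
\end{proof}

We now show that the current through a cut is local, up to a bounded error.

\begin{Proposition}\label{Proposition:Local}
Fix a half-plane $D$ and a geodesic ray $\gamma\subset D$ which starts at $p$ and avoids the vertices. There are uniform constants $\rho_0$ and $C$ such that, whenever $\psi$ solves on $D$, the vector $GB_\gamma\psi$ lies within $C\norm{\psi}_D$ of $\GGG_{\rho_0}$.
\end{Proposition}

\subsection{Proof of Proposition \ref{Proposition:Local}}
\subsubsection{Choice of the half-plane}
It is enough to treat one pair $(D,\gamma)$. Given another pair $(D',\gamma')$, choose $h$ with $hD\subset D'$ by (G3). If $\psi$ solves on $D'$, then $U_h^*\psi$ solves on $D$. Proposition \ref{Proposition:Cuts}, applied to $\gamma'$ and to $[p,hp]$ followed by $h\gamma$, gives
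$$\norm{GB_{\gamma'}\psi-\Phi_h\psi-U_hGB_\gamma U_h^*\psi}\leq3\norm{\psi}_{D'} .$$
By \eqref{eq:Phi}, this transfers the assertion to $(D',\gamma')$.

Choose a half-plane $D_0\ni p$ whose complement is so far from $p$ that $D_0\cap s^{-1}D_0$ contains a half-plane for each $s\in S$. Choose $\gamma\subset D_0$. Choose a half-plane $D\supset D_0$ containing every edge that meets $D_0$. Then
$$\Sfrak=\{g\in\Gamma:gD\subset D_0\}$$
is a semigroup. By (G3) it contains elements $g_1,g_2,\dots$ of $[\Gamma,\Gamma]$ such that the sets $g_iD$ are disjoint. Since $g_1g_2D$ and $g_2g_1D$ are disjoint, $g_1$ and $g_2$ do not commute.

\subsubsection{A self-similarity relation}
Let $\HHH_D$ be the closure of the space of vectors $\one_D\psi$ with $\psi$ solving on $D$. Let $Z:\HHH_D\to\HHH$ be the restriction of $GB_\gamma$. By the choice of $D$ we have $GB_\gamma\psi=Z\one_D\psi$. The operator $Z$ is bounded, though not uniformly.

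For $g\in\Sfrak$ the operator $T_g=\one_DU_g^*$ maps $\HHH_D$ into itself, and $\norm{T_gv}=\norm{v}_{gD}$. Therefore
\begin{equation}\label{eq:Row}
\norm{T_g}\leq1,\qquad\sum_i\norm{T_{g_i}v}^2\leq\norm{v}^2\quad(v\in\HHH_D).
\end{equation}
Comparing $\gamma$ with $[p,gp]$ followed by $g\gamma$, all of which lie in $D_0$, we obtain from Proposition \ref{Proposition:Cuts} that on $\HHH_D$
\begin{equation}\label{eq:Similar}
\norm{Z-U_gZT_g-\Phi_g}\leq3\qquad(g\in\Sfrak).
\end{equation}

\subsubsection{The large part of $Z$ has bounded rank}
Put
$$s_k=\inf\{\norm{Z-Z_0}:\rank Z_0\leq k\}<\infty .$$
We prove two inequalities between these numbers.

First let $\rank Z_0\leq k$, and average \eqref{eq:Similar} over $g_1,\dots,g_{100}$. By \eqref{eq:Row} and the Cauchy--Schwarz inequality,
$$\Bigl\Vert\frac1{100}\sum_{i=1}^{100}U_{g_i}(Z-Z_0)T_{g_i}\Bigr\Vert\leq\frac{\norm{Z-Z_0}}{10}.$$
The terms $U_{g_i}Z_0T_{g_i}$ and $\Phi_{g_i}$ have total rank at most $100k+C_1$, with $C_1$ uniform. Hence
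\begin{equation}\label{eq:Up}
s_{100k+C_1}\leq s_k/10+3 .
\end{equation}

Next let $\rank Z_0\leq N$ and put $\delta=\norm{Z-Z_0}$. Apply Proposition \ref{Proposition:Translate} to the range of $Z_0$, obtaining $g$ and $\Pi$. By \eqref{eq:Similar},
$$\norm{Z_0-U_gZ_0T_g-\Phi_g}\leq2\delta+3 .$$
Multiplication by $\Pi$ fixes the first term and kills the second. So $\norm{Z_0-\Pi\Phi_g}\leq4\delta+6$ and $\norm{Z-\Pi\Phi_g}\leq5\delta+6$. By \eqref{eq:Phi} there is a uniform $C_2$ such that
\begin{equation}\label{eq:Down}
s_k\leq5s_N+6\qquad\mbox{whenever }k\geq C_2\log(N+2).
\end{equation}

Fix a uniform $k$ with $k\geq C_2\log(100k+C_1+2)$. Then \eqref{eq:Up} and \eqref{eq:Down} give $s_k\leq s_k/2+21$, that is, $s_k\leq42$. Take $Z_0$ of rank $k'\leq k$ with $\norm{Z-Z_0}\leq43$, and let $v_1,\dots,v_{k'}$ be an orthonormal basis of $(\ker Z_0)^\perp$ in $\HHH_D$. Writing $\xi_i=Zv_i$, we have
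\begin{equation}\label{eq:Rank}
\Bigl\Vert Zv-\sum_j\langle v_j,v\rangle\xi_j\Bigr\Vert\leq43\norm{v}\qquad(v\in\HHH_D),
\end{equation}
where the inner product is linear in its second argument. If $k'=0$ we are done.

\subsubsection{The large part of $Z$ is local}
Call a vector {\em nearly local} if it lies within a uniform distance of $\GGG_{\rho'}$ for a uniform $\rho'$. This property is preserved by $U_g$ for $g$ in a fixed finite set. It is also preserved by linear combinations of uniformly bounded length with uniformly bounded coefficients. By \eqref{eq:Rank} it remains to show that each $\xi_i$ is nearly local.

For $g\in\Sfrak$ put $t_g(i,j)=\langle v_j,T_gv_i\rangle$, so that $\norm{t_g}\leq1$. Apply \eqref{eq:Similar} to $v_i$, multiply by $U_g^*$, and use \eqref{eq:Phi} and \eqref{eq:Rank}. We find that for each fixed $g\in\Sfrak$,
\begin{equation}\label{eq:Relator}
U_g^*\xi_i-\sum_jt_g(i,j)\xi_j\quad\mbox{is nearly local.}
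\end{equation}
By \eqref{eq:Row}, the squared Hilbert--Schmidt norms of $t_{g_1},t_{g_2},\dots$ have sum at most $k$. So $\norm{t_{g_l}}\leq1/2$ for some $l\leq4k$.

Let $\FF$ be the free group on $S$, acting on $\HHH$ by $s\mapsto U_s$. A word $w$ with image $g$ in $\Gamma$ acts as a unimodular multiple of $U_g$. If $g\in\Sfrak$, then \eqref{eq:Relator} holds with $w^{-1}$ in place of $U_g^*$ and a unimodular multiple $t_w$ of $t_g$ in place of $t_g$.

For each $s\in S$ use (G3) to fix a word $w_s$ whose image maps $D$ into $D_0\cap s^{-1}D_0$. Then $w_s$ and $sw_s$ both have images in $\Sfrak$. Fix lifts of $g_1,\dots,g_{4k}$ to $[\FF,\FF]$, and let $w_0$ be the lift of $g_l$. The set
$$E=\{w_0\}\cup\{w_s,\ sw_s:s\in S\}$$
generates $\FF$. There are only finitely many possibilities for $(l,k')$, and this list does not depend on $B$ or $\theta$. So Proposition \ref{Proposition:Algebra} and \eqref{eq:Relator} show that each $\xi_i$ is nearly local. \qed

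\subsection{Proof of Theorem \ref{Theorem:Current}}\label{subsection:ProofCurrent}
\subsubsection{Definition of $\Psi$}
Fix closed half-planes $D_1,D_2,D_3$ containing $p$ such that the open arcs at infinity of their complements cover the circle. Fix rays $\gamma_j\subset D_j$ which start at $p$ and avoid the vertices. By the Lebesgue number lemma there is $R_0$ such that every half-plane at distance at least $R_0$ from $p$ is disjoint from some $D_j$.

Let $\rho_0$ be valid in Proposition \ref{Proposition:Local} for all three pairs $(D_j,\gamma_j)$. Apply Proposition \ref{Proposition:Translate} to the subspace $\GGG_{\rho_0}$, with $\Sfrak=\Gamma$. We get $h\in\Gamma$ with $|h|\leq C$, and $\Pi:\HHH\to\GGG_{\rho_0}$ of norm at most $2$ which fixes $\GGG_{\rho_0}$ and kills $U_h\GGG_{\rho_0}$. Put
$$\Psi=\Pi\,\Phi_h .$$
Property (i) holds for a large uniform $\rho$.

\subsubsection{Comparison of $\Psi$ with a cut}
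Let $\dist(p,H)\geq R_0+\dist(p,hp)$, and let $\psi$ solve on $H^c$. Write $\approx$ for equality up to an error of norm at most $C\norm{\psi}_{H^c}$. Choose $j$ and $j'$ such that $D_j$ and $hD_{j'}$ lie in $H^c$. By Proposition \ref{Proposition:Local}, applied to $\psi$ and to $U_h^*\psi$, there are $\xi\in\GGG_{\rho_0}$ and $\xi'\in U_h\GGG_{\rho_0}$ with
$$GB_{\gamma_j}\psi\approx\xi,\qquad GB_{h\gamma_{j'}}\psi\approx\xi' .$$
Proposition \ref{Proposition:Cuts} in the half-plane $H^c$ gives $\Phi_h\psi\approx\xi-\xi'$. Applying $\Pi$ we get $\Psi\psi\approx\xi$. One more use of Proposition \ref{Proposition:Cuts} yields
\begin{equation}\label{eq:Stream}
\Psi\psi\approx GB_\gamma\psi\qquad\mbox{for every cut $\gamma\subset H^c$ starting at $p$.}
\end{equation}

\subsubsection{Proof of (ii)}
Let $e=e_s$. If $R$ is a large enough uniform constant, then \eqref{eq:Stream} applies after translation by $\ell(e)$ and by $r(e)$. Let $\gamma'\subset H^c$ be a ray from $r(e)p$ avoiding the vertices, and let $\gamma$ be $[\ell(e)p,r(e)p]$ followed by $\gamma'$. Then
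$$\Psi_{\ell(e)}\psi\approx GB_\gamma\psi=GB_e\psi+GB_{\gamma'}\psi\approx GB_e\psi+\Psi_{r(e)}\psi .$$
By \eqref{eq:J} this says that $J_e\psi\approx0$. \qed

\section{The generalized resolvent}\label{section:Generalized}
We now embed $G_1$ in a larger object which is uniformly bounded, and which satisfies a Schwinger--Dyson equation in which $b$ does not appear.

\subsection{Definition of $K$}
Take $\rho$, $R$ and $\Psi$ from Theorem \ref{Theorem:Current}. Put $N=m\,\#\Ball_\rho$ and $R_1=\rho+R+1$. Choose an isometry $u:\CC^N\to\HHH$ with range $\GGG_\rho$. We also view $u$ as a function $\Gamma\to\Mat_{m\times N}$. Define
$$\iota:\HHH\to\CC^m\oplus(\CC^N)^S,\qquad \iota\psi=\bigl(\psi(1),\ (u^*J_{e_s}\psi)_{s\in S}\bigr).$$
This map depends only on the restriction of $\psi$ to $\Ball_\rho$. The {\em generalized resolvent} is the matrix-valued function
$$K(x)=\iota\,U_x^*u\quad(|x|\geq R_1),\qquad K(x)=0\quad(|x|<R_1).$$
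Denote its block rows by $K_0$ and $K_s$, $s\in S$. For $|x|\geq R_1$ we have
\begin{equation}\label{eq:Blocks}
K_0(x)=u(x),\qquad J_{xe_s}u=U_x\,u\,K_s(x).
\end{equation}
The columns of $G_1$ lie in $\GGG_\rho$. Hence there is $c\in\Mat_{N\times m}$, on whose size we have no control, such that
\begin{equation}\label{eq:Recover}
G_1(x)=K_0(x)\,c\qquad(|x|\geq R_1).
\end{equation}

\subsection{The universal equation}
Choose a uniform $R_2\geq R_1$ so large that for $|y|\geq R_2$ the following hold: $f_y=0$ on $\Ball_\rho$, $f_y=1$ on $y\Ball_\rho$, and the lower bound in \eqref{eq:Support} is at least $R_1$. For functions $K'$ and $K''$ of the same shape as $K$ put
$$\QQQ_\theta(K',K'')(y)=\sum_{x\in\Gamma}\sum_{s\in S}df_y(x,xs)\,\sigma(x,x^{-1}y)\,K'(x^{-1}y)K''_s(x)\qquad(y\neq1),$$
and let the value at $y=1$ be $0$. Proposition \ref{Proposition:Bilinear} applies to $\QQQ_\theta$. Since $\omega$ is bounded, $\theta\mapsto\QQQ_\theta$ extends to an entire function on $\CC^d$ with values in the bounded bilinear maps on $\Bfrak$.

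\begin{Proposition}\label{Proposition:K}
There is a uniform constant $C_0$ such that
\begin{eqnarray}
\label{eq:KBound}&&\norm{K}_0\leq C_0,\\
\label{eq:KSD}&&K(y)=\QQQ_\theta(K,K)(y)\quad\mbox{for }|y|\geq R_2 .
\end{eqnarray}
\end{Proposition}
\begin{proof}
Let $|x|\geq R_1$. Draw the perpendicular to $[1,x]$ at distance $R$ from $x$, and let $H_x$ be the half-plane that it bounds on the side of $1$. Then $H_x\supset\Ball_\rho$ and $\dist(x,H_x)=R$. For $\psi\in\GGG_\rho$, Theorem \ref{Theorem:Current}(ii) translated by $x$ gives
$$\norm{J_{xe_s}\psi}\leq C\norm{\psi}_{H_x^c}.$$
By (G1), every $y\in H_x^c$ satisfies $|y|\geq|x|+\dist(x,y)-C$. By (G2), the sets $H_x^c$ with $x\in\Gamma_r$ therefore have uniformly bounded overlap. Square the last display, and sum over these $x$ and over the $N$ columns $\psi$ of $u$. By \eqref{eq:Blocks} this bounds $\norm{K_s}_0$. Since $\norm{K_0}_0^2\leq N$, we obtain \eqref{eq:KBound}.

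Now let $|y|\geq R_2$, $f=f_y$ and $\psi\in\GGG_\rho$. Then $fB\psi=0$, so \eqref{eq:Commutator} gives
$$f\psi=\sum_edf(e)\,GB_e\psi ,$$
where $e$ runs over the edges $xe_s$. The families $df(e)$, $\norm{GB_e\psi}$ and $\norm{\Psi_g\psi}$ are square summable, the last by Theorem \ref{Theorem:Current}(i). So this series and the next converge absolutely. The sum of $df$ around a face is zero, whence
$$\sum_edf(e)\bigl(\Psi_{\ell(e)}-\Psi_{r(e)}\bigr)\psi=0 .$$
We may thus replace $GB_e$ by $J_e$. By \eqref{eq:Blocks} and the choice of $R_2$,
$$fu=\sum_{x,s}df(x,xs)\,U_x\,u\,K_s(x).$$
Apply $\iota U_y^*$ to both sides. The left side becomes $K(y)$, because $f=1$ on $y\Ball_\rho$. By \eqref{eq:Phases} the right side becomes $\QQQ_\theta(K,K)(y)$.
\end{proof}

\section{Proof of Theorem \ref{Theorem:Main}}\label{section:Proof}
Let $\KKK$ be the set of all pairs $(\theta,K)\in[0,1]^d\times\Bfrak$ satisfying \eqref{eq:KBound} and \eqref{eq:KSD}, whether or not they come from an operator. It is closed, and bounded in $[0,1]^d\times\Bfrak_0$. Hence it is compact in $[0,1]^d\times\Bfrak$.

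\begin{Proposition}\label{Proposition:Charts}
There are finitely many pairs $(\Delta,\varphi)$, where $\Delta$ is a closed polydisc in some $\CC^d\times\CC^j$ and $\varphi$ is a holomorphic map from a neighborhood of $\Delta$ to $\Bfrak$, with the following property. For every $(\theta,K)\in\KKK$, one of the pairs has a point $(\theta,\zeta)\in\Delta$ with $K=\varphi(\theta,\zeta)$.
\end{Proposition}
\begin{proof}
Fix $(\theta_*,K_*)\in\KKK$. Since $K_*\in\Bfrak_0$, Proposition \ref{Proposition:Bilinear} shows that
$$X\mapsto\QQQ_{\theta_*}(X,K_*)+\QQQ_{\theta_*}(K_*,X)$$
maps $\Bfrak$ boundedly into $\Bfrak_{1/8}$, so it is compact on $\Bfrak$. The identity minus this map is Fredholm of index zero. It becomes invertible after adding a suitable operator $F$ of finite rank. By the inverse function theorem,
$$\Xi(\theta,K)=\bigl(\theta,\ K-\QQQ_\theta(K,K)+FK\bigr)$$
is biholomorphic near $(\theta_*,K_*)$ in $\CC^d\times\Bfrak$.

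Let $\WWW$ be the finite-dimensional space spanned by the range of $F$ and the functions supported in $\Ball_{R_2}$. By \eqref{eq:KSD}, $\Xi$ maps $\KKK$ into $\CC^d\times\WWW$. Let $\Delta$ be a small closed polydisc in $\CC^d\times\WWW$ centered at $\Xi(\theta_*,K_*)$, and let $\varphi$ be the second component of the local inverse of $\Xi$. This pair covers a neighborhood of $(\theta_*,K_*)$ in $\KKK$. Compactness finishes the proof.
\end{proof}

\subsection{A subanalytic set of trial solutions}
Let $\PPP$ be any subanalytic set of pairs $(\theta,b)$ on which $B$ is invertible. We show that each $G_1(x)$ is subanalytic on $\PPP$.

Fix one pair $(\Delta,\varphi)$, and let $\varphi_0$ be the first block row of $\varphi$. Consider tuples $(\theta,\zeta,b,c,h)$, where $(\theta,\zeta)\in\Delta$, $(\theta,b)\in\PPP$, $c\in\Mat_{N\times m}$, and $h:\Gamma\to\Mat_m$ is supported in $\Ball_{R_1}$. To such a tuple attach
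$$Y=h+\varphi_0(\theta,\zeta)\,c\ \in\Bfrak .$$
Let $\YYY$ be the set of tuples for which $Y$ solves the Schwinger--Dyson equation \eqref{eq:SD}.

Each scalar equation in \eqref{eq:SD} is polynomial in $(b,c,h)$. Its coefficients are holomorphic near $\Delta$, by Proposition \ref{Proposition:Bilinear} and the boundedness of $\omega$. By (S4), $\YYY$ is subanalytic. No bound on $b$, $c$ or $h$ is needed for this.

\subsection{Identification of the Green function}
Let $\YYY_0\subset\YYY$ be the set where $Y=G_1$. Both $Y$ and $G_1$ are continuous maps from $\YYY$ to $\Bfrak$, so $\YYY_0$ is closed in $\YYY$. By Proposition \ref{Proposition:Stability} it is also open. It is thus a union of connected components of $\YYY$, and by (S2) it is subanalytic.

By Propositions \ref{Proposition:K} and \ref{Proposition:Charts} and formula \eqref{eq:Recover}, every point of $\PPP$ lies under one of the finitely many sets $\YYY_0$. Hence for each $x$ the graph of $G_1(x)$ over $\PPP$ is the union of the images of these sets under the subanalytic maps
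$$(\theta,\zeta,b,c,h)\mapsto(\theta,b,Y(x)).$$
By (S1) this graph is subanalytic.

\subsection{End of the proof}
By \eqref{eq:Periodic}, \S\ref{subsection:Index} and \S\ref{subsection:Linearization}, we have now shown that $A^{-1}(x,y)$ is subanalytic on every subanalytic subset of $\III$. It remains to show that $\III$ itself is subanalytic.

Self-adjointness of $A$ is a subanalytic condition on $(\theta,a)$, and it makes $A-z$ invertible for $\Im z>0$. So $M_A(z)$ is subanalytic in $(\theta,a,z)$ for such $A$ and $z$. The spectrum of $A$ is the closure of the set
$$\Bigl\{t\in\RR:\ \limsup_{\eta\downarrow0}\Im M_A(t+\ii\eta)>0\Bigr\},$$
because this set carries $\mu_A$ and lies in its support. By (S1), invertibility is therefore a subanalytic condition among self-adjoint operators, for every choice of $n$ and $\Omega$.

Finally, a general $A$ is invertible if and only if the self-adjoint operator
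$$\begin{bmatrix}0&A\\ A^*&0\end{bmatrix}$$
is invertible, and the coefficients of the latter are subanalytic in $(\theta,a)$. Hence $\III$ is subanalytic, and Theorem \ref{Theorem:Main} follows. \qed

\begin{thebibliography}{99}
\bibitem{Anderson} G. W. Anderson, {\em A local limit law for the empirical spectral distribution of the anticommutator of independent Wigner matrices}, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 51} (2015).
\bibitem{Aomoto} K. Aomoto, {\em Spectral theory on a free group and algebraic curves}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 31} (1984).
\bibitem{AJ} A. Avila and S. Jitomirskaya, {\em The Ten Martini Problem}, Ann. of Math. {\bf 170} (2009).
\bibitem{ABS} N. Avni, J. Breuer and B. Simon, {\em Periodic Jacobi matrices on trees}, Adv. Math. {\bf 370} (2020).
\bibitem{Bordenave} C. Bordenave, {\em Logarithmic regularity of spectral measures on infinite graphs}, arXiv:2606.03006.
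\bibitem{CHMM} A. Carey, K. Hannabuss, V. Mathai and P. McCann, {\em Quantum Hall effect on the hyperbolic plane}, Comm. Math. Phys. {\bf 190} (1998).
\bibitem{CT} J.-M. Combes and L. Thomas, {\em Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. {\bf 34} (1973).
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, {\em Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. {\bf 44} (2000).
\bibitem{vdD} L. van den Dries, {\em A generalization of the Tarski--Seidenberg theorem, and some nondefinability results}, Bull. Amer. Math. Soc. {\bf 15} (1986).
\bibitem{DM} L. van den Dries and C. Miller, {\em Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996).
\bibitem{Frisch} J. Frisch, {\em Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. {\bf 4} (1967).
\bibitem{Gouezel} S. Gou\"ezel, {\em Local limit theorem for symmetric random walks in Gromov-hyperbolic groups}, J. Amer. Math. Soc. {\bf 27} (2014).
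\bibitem{GL} S. Gou\"ezel and S. Lalley, {\em Random walks on co-compact Fuchsian groups}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 46} (2013).
\bibitem{Grabowski} \L. Grabowski, {\em Group ring elements with large spectral density}, Math. Ann. {\bf 363} (2015).
\bibitem{Higman} G. Higman, {\em The units of group-rings}, Proc. London Math. Soc. {\bf 46} (1940).
\bibitem{Kesten} H. Kesten, {\em Full Banach mean values on countable groups}, Math. Scand. {\bf 7} (1959).
\bibitem{Lott} J. Lott, {\em Heat kernels on covering spaces and topological invariants}, J. Differential Geom. {\bf 35} (1992).
\bibitem{LL} J. Lott and W. L\"uck, {\em $L^2$-topological invariants of $3$-manifolds}, Invent. Math. {\bf 120} (1995).
\bibitem{LZ} A. Lubotzky and E. Zelmanov, {\em Dimension expanders}, J. Algebra {\bf 319} (2008).
\bibitem{Luck} W. L\"uck, {\em $L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
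\bibitem{MM} M. Marcolli and V. Mathai, {\em Twisted index theory on good orbifolds, I: noncommutative Bloch theory}, Commun. Contemp. Math. {\bf 1} (1999).
\bibitem{Nachmias} A. Nachmias, {\em Regular hyperbolic tilings have no $\ell^2$ eigenfunctions}, arXiv:2609.11857.
\bibitem{NR} W. Neumann and L. Reeves, {\em Central extensions of word hyperbolic groups}, Ann. of Math. {\bf 145} (1997).
\bibitem{Sauer} R. Sauer, {\em Power series over the group ring of a free group and applications to Novikov--Shubin invariants}, in: High-dimensional manifold topology, World Scientific, 2003.
\bibitem{SUTB} A. Stegmaier, L. K. Upreti, R. Thomale and I. Boettcher, {\em Universality of Hofstadter butterflies on hyperbolic lattices}, Phys. Rev. Lett. {\bf 128} (2022), 166402.
\end{thebibliography}
\end{document}
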